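\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\rd}{\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pol}{Pol}
\allowdisplaybreaks[2]
\title{ON THE REGULARITY OF REAL HESSIAN TYPE EQUATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine which real Hessian type equations defined by a right-Noetherian polynomial have interior regularity. All viscosity solutions are smooth if and only if the largest real roots of the polynomial and of its successive derivatives are strictly decreasing. The same condition is necessary and sufficient for solvability on every closed Riemannian manifold with every background tensor, up to adding a constant multiple of the metric. Under this condition we prove an interior $C^2$ estimate on Riemannian manifolds, with no convexity or subsolution assumption. The results apply to equations of Krylov type, to sum Hessian equations, and to the critical and supercritical special Lagrangian equation.
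\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

Heinz~\cite{Hei59} proved the interior $C^2$ estimate for the Monge-Amp\`ere equation in the plane. Pogorelov~\cite{Pog78} found singular solutions in higher dimensions, and Urbas~\cite{Urb90} extended them to the $\sigma_k$ equation for $k\ge3$. For the $\sigma_2$ equation, the interior estimate was proved by Warren-Yuan~\cite{WY09} in dimension three, by Shankar-Yuan~\cite{SY25} in dimension four, and by Li-Wu~\cite{LW26a} in all dimensions. Wang-Yuan~\cite{WY14} obtained it for the special Lagrangian equation with critical or supercritical phase.

For the quotient $\sigma_k/\sigma_l$, the answer depends on $k-l$. Lu~\cite{Lu25} proved the estimate for $k=n$ and $k-l\le2$, and gave singular solutions for $k-l\ge3$. Qiu-Yan~\cite{QY26} and Li-Wu~\cite{LW26b} treated all admissible solutions when $k-l\le2$, and right-hand sides of low regularity are considered in~\cite{Inh26}. Li-Wu also note that their argument extends to some further Hessian equations \cite[Remark~1.2]{LW26b}.

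On a closed Riemannian manifold, Guan~\cite{Gua14} and Sz\'ekelyhidi~\cite{Sze18} proved second-order estimates for concave equations in the presence of a subsolution. Sz\'ekelyhidi asked for conditions that guarantee such a subsolution. For quotient operators, the difficulty goes back to Urbas~\cite{Urb02} and Delano\"e~\cite{Del03}. Sroka~\cite{Sro25} showed that no subsolution has to be assumed for $\sigma_2/\sigma_1$ on surfaces (see also~\cite{GS25}).

All the polynomial equations named above belong to one family, which is parametrized by the right-Noetherian polynomials of Lin~\cite{Lin23}. Fang-Ma~\cite{FM26a,FM26b} developed the algebraic and elliptic theory of this family in every degree. On K\"ahler manifolds its complex counterpart is obstructed by subvarieties, and numerical criteria for solvability were proved by Chen~\cite{Che21}, Chen-Nie-Xu~\cite{CNX26} and Fu-Li-Zhang-Zhang~\cite{FLZZ26a}.

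In the real case, one would like to read both interior regularity and global solvability from the polynomial. We show that the two properties are equivalent, and we characterize them by a condition on roots.

\subsection{Main results}

Let
\[
 p(t)=\sum_{i=0}^d a_it^i,\qquad a_d=1,\qquad 2\le d\le n,
\]
be a real polynomial. It is \emph{right-Noetherian} if each $p^{(j)}$, $0\le j<d$, has a largest real root $r_j$, and $r_0\ge r_1\ge\cdots\ge r_{d-1}$. We call it \emph{strongly strict} if
\[
 r_0>r_1>\cdots>r_{d-1}.
\]
Its polarization in $n$ variables is
\[
 P(\lambda)=\Pol_n(p)(\lambda)=\sum_{i=0}^d a_i\binom ni^{-1}\sigma_i(\lambda).
\]
Write $\one=(1,\ldots,1)$, and let $C_p\subset\R^n$ be the component of $\{P>0\}$ that contains $t\one$ for large $t$. A symmetric $2$-tensor is said to lie in $C_p$, $\overline C_p$ or $\partial C_p$ if its eigenvalues with respect to the metric do.

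Let $(M,g)$ be a Riemannian manifold of dimension $n$, let $\chi$ be a smooth symmetric $2$-tensor, and let $\psi$ be a smooth positive function. We study the equation
\begin{equation}\label{eq:main}
 \psi^{-1}(\chi+\nabla^2u)\in\partial C_p .
\end{equation}
It is the outermost branch of $\sum_i a_i\binom ni^{-1}\psi^{d-i}\sigma_i(\chi+\nabla^2u)=0$.

A continuous function $u$ on an open subset of $\R^n$ is a \emph{viscosity solution} of $\nabla^2u\in\partial C_p$ if the following two conditions hold at every point. The Hessian of any $C^2$ function touching $u$ from above lies in $\overline C_p$. The Hessian of any $C^2$ function touching $u$ from below lies outside $C_p$.

\begin{theorem}\label{thm:classification}
Let $p$ be right-Noetherian of degree $2\le d\le n$. The following are equivalent.
\begin{enumerate}
\item $p$ is strongly strict.
\item Every viscosity solution of $\nabla^2u\in\partial C_p$ on an open subset of $\R^n$ is smooth.
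\item For every closed connected Riemannian $n$-manifold $(M,g)$ and every smooth symmetric $2$-tensor $\chi$, there are $t\in\R$ and $u\in C^\infty(M)$ with $\chi+tg+\nabla^2u\in\partial C_p$.
\end{enumerate}
\end{theorem}

When (1) fails, we construct a viscosity solution that is not $C^{1,1}$, and a torus on which the equation in (3) has no $C^2$ solution. When (1) holds, statements (2) and (3) follow from the next two theorems.

\begin{theorem}\label{thm:interior}
Suppose that $p$ is strongly strict. Let $\Omega'\Subset\Omega\Subset M$ be open sets, and let $u\in C^\infty(\Omega)$ be a bounded solution of \eqref{eq:main}. Then
\[
 \sup_{\Omega'}\bigl(|\nabla u|+|\nabla^2u|\bigr)\le C,
\]
where $C$ depends only on $p$, $(M,g)$, $\Omega'$, $\Omega$, a positive lower bound for $\psi$, and upper bounds for $\|\chi\|_{C^2(\Omega)}$, $\|\psi\|_{C^2(\Omega)}$ and $\osc_\Omega u$.
\end{theorem}

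\begin{theorem}\label{thm:closed}
Suppose that $p$ is strongly strict and that $M$ is closed and connected. For all $\chi$ and $\psi$ as above, there is a unique pair $(t,u)\in\R\times C^\infty(M)$ such that
\[
 \psi^{-1}(\chi+tg+\nabla^2u)\in\partial C_p,\qquad \int_Mu=0.
\]
\end{theorem}

Theorem~\ref{thm:closed} requires no subsolution, no curvature condition, and no positivity of $\chi$. For right-Noetherian polynomials of degree $d$, strong strictness is an open condition on all $d$ coefficients. It is easy to test, as the following examples show.

\begin{corollary}\label{cor:examples}
Let $2\le k\le n$, and consider each equation on the branch $\partial C_p$. The statements of Theorem~\ref{thm:classification} hold
\begin{enumerate}
\item for the Krylov type equation $\sigma_k=\sum_{l<k}c_l\sigma_l$ with $c_l\ge0$, if and only if $c_{k-1}+c_{k-2}>0$;
\item for the sum Hessian equation $\sigma_k+a\sigma_{k-1}=1$ with $a>0$, if and only if $k\le3$;
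\item for a polynomial $p$ with only real roots, if and only if its largest root is simple.
\end{enumerate}
\end{corollary}

The equations in (1) were introduced by Krylov~\cite{Kry95}. They contain the $\sigma_2$ equation and the Hessian quotients, so we recover the threshold $k-l\le2$. Part (3) contains the equation $\sum_i\arctan\lambda_i=\Theta$ for $n\ge3$ and $(n-2)\pi/2\le\Theta<n\pi/2$. There $p$ is a multiple of $\operatorname{Im}\bigl(e^{-\sqrt{-1}\Theta}(1+\sqrt{-1}\,t)^n\bigr)$. The Euclidean estimates for these special cases are due to the authors cited above. Our proof treats them together.

The main step is to build a subsolution from the solution itself. We average $u$ against a kernel that behaves like $|y|^{-n-1}$ between two scales $s_1\ll s_0$. Suppose that a matrix in $\overline C_p$ has second derivative $a$ in some direction. Then its restriction to a transverse hyperplane lies inside the projected cone by an amount of order $1/a$. Along a geodesic, the integral of $a$ is controlled by the gradient of $u$. Since $\int\rd s/s$ diverges, the total gain exceeds every error that is linear in the scale, including the cost of a cutoff.

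A logarithmic divergence of this kind underlies strict convexity for the planar Monge-Amp\`ere equation. Mooney~\cite{Moo21} proved strict $2$-convexity for convex solutions of the $\sigma_2$ equation and combined it with the Pogorelov type estimate of Chou-Wang~\cite{CW01}. We follow the same order, using the subsolution inequality of \cite{Gua14,Sze18} in the last step. A directional estimate for Hessian quotients also plays a role in~\cite{Inh26}.

Section~\ref{sec:preliminaries} contains the polynomial inequalities. In Section~\ref{sec:barrier} we prove the gradient estimate and construct the subsolution. Interior regularity is proved in Section~\ref{sec:interior}, and existence on closed manifolds in Section~\ref{sec:closed}. In Section~\ref{sec:singular} we give the counterexamples and complete the classification.

\medskip
\noindent\textbf{Declaration on the use of AI.}
This manuscript, including its proofs, was produced by an AI system.

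\section{Preliminaries}\label{sec:preliminaries}

\subsection{Polynomial cones}

Let $\Gamma_d=\{\sigma_1>0,\ldots,\sigma_d>0\}$. We write $\lambda|i$ for the vector obtained by deleting $\lambda_i$, and set $x^\pm=\max\{\pm x,0\}$. Put $\partial_I=\prod_{i\in I}\partial_i$ for $I\subset\{1,\ldots,n\}$, and put $D=\sum_i\partial_i$. Then
\[
 DP=\Pol_n(p'),\qquad \partial_iP(\lambda)=\tfrac1n\Pol_{n-1}(p')(\lambda|i).
\]
Since $P$ is symmetric and affine in each variable,
\begin{equation}\label{eq:difference}
 \partial_iP-\partial_kP=(\lambda_k-\lambda_i)\,\partial_i\partial_kP .
\end{equation}
The same identity holds with $\partial_IP$ in place of $P$ when $i,k\notin I$.

We use the following results of Lin~\cite{Lin23} and Fang-Ma~\cite{FM26a}. They are stated in this form by Fu-Li-Zhang-Zhang \cite[Section~2.1]{FLZZ26b}, and the last inclusion is \cite[Lemma~2.1]{FLZZ26b}.

\begin{proposition}\label{prop:cones}
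Let $p$ be right-Noetherian of degree $1\le d\le n$.
\begin{enumerate}
\item $C_p$ is convex, and $P^{1/d}$ is concave on $C_p$.
\item $C_p=\{\lambda:\partial_IP(\lambda)>0\text{ for all }|I|\le d\}$.
\item $C_p\subset r_{d-1}\one+\Gamma_d$ and $C_p+\Gamma_d\subset C_p$.
\end{enumerate}
\end{proposition}

It follows that $\overline C_p+\Gamma_d\subset C_p$, and that $C_p$ is preserved by adding a vector with nonnegative entries. The corresponding set of symmetric matrices is convex and is preserved by adding a nonnegative matrix.

Replacing $p(t)$ by $p(t-c)$ translates $C_p$ by $c\one$. This only changes $\chi$ to $\chi+c\psi g$, or $u$ to $u+c|x|^2/2$ in the Euclidean problem. We are therefore free to translate $p$.

\subsection{Strongly strict polynomials}

\begin{lemma}\label{lem:derivatives}
If $p$ is strongly strict of degree $d\ge1$, there is $c>0$ such that
\[
 D^jP\ge c\,D^{j+1}P\quad\text{on }\overline C_p\quad\text{for all }j\ge1 .
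\]
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=1$ being trivial. By Proposition~\ref{prop:cones}(2), $C_p$ is contained in the cone of $p'/d$ in $n$ variables. The inequalities with $j\ge2$ thus hold by induction, with some constant $c_1$.

Each $p^{(j)}$ changes sign at $r_j$ and is positive on $(r_j,\infty)$. Hence its largest real root varies continuously under small changes of the coefficients. In particular, $p+\varepsilon p''$ is right-Noetherian for small $\varepsilon>0$. Its polarization is $\widetilde P=P+\varepsilon D^2P$, and its cone contains $C_p$ by Proposition~\ref{prop:cones}(2). By the concavity of $\log\widetilde P$ in the direction $\one$, we have on $C_p$
\[
 (DP+\varepsilon D^3P)^2=(D\widetilde P)^2\ge\widetilde P\,D^2\widetilde P\ge\varepsilon(D^2P)^2 .
\]
Therefore $DP\ge(\sqrt\varepsilon-\varepsilon/c_1)D^2P$. The coefficient is positive for small $\varepsilon$.
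\end{proof}

From here to the end of Section~\ref{sec:closed}, we assume that $p$ is strongly strict, that $d\ge2$, and that $r_{d-1}=1$. Then
\begin{equation}\label{eq:normalization}
 \overline C_p\subset\one+\overline\Gamma_d\subset\Gamma_d\subset\Gamma_2 .
\end{equation}
Let $C_p'\subset\R^{n-1}$ be the cone of $p'/d$ in $n-1$ variables. If $\lambda\in C_p$, then $\lambda|i\in C_p'$ for every $i$. Conversely, Proposition~\ref{prop:cones}(2) shows that $(x,\mu)\in C_p$ for all large $x$, locally uniformly in $\mu\in C_p'$. Define
\[
 \eta(\mu)=\sup\{t\in\R:\mu-t\one\in C_p'\},\qquad\mu\in\R^{n-1}.
\]
This function is finite, symmetric and concave, and $C_p'=\{\eta>0\}$.

\begin{lemma}\label{lem:negative}
Let $\lambda\in\overline C_p$ and $i\ne k$. If $\lambda_i\le0$ and $\lambda_k\le0$, then
\[
 |\lambda_k|\,\partial_i\partial_kP\le n\,\partial_iP .
\]
\end{lemma}

\begin{proof}
For $\mu\in C_p'$, Proposition~\ref{prop:cones}(3) gives $\mu\in\Gamma_{d-1}$, and so $(1+t)\mu\in C_p'$ for all $t\ge0$. The function $(\partial_iP)^{1/(d-1)}$ is positive and concave on this ray, hence nondecreasing. By continuity,
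\[
 \sum_{l\ne i}\lambda_l\,\partial_i\partial_lP\ge0\quad\text{on }\overline C_p .
\]
If $\lambda_l>0$, then \eqref{eq:difference} and $\lambda_i\le0$ give $\lambda_l\partial_i\partial_lP\le\partial_iP-\partial_lP\le\partial_iP$. The lemma follows by summing over these indices.
\end{proof}

The next inequality is the algebraic core of the paper.

\begin{proposition}\label{prop:gain}
There is $c>0$ with the following property. If $\lambda\in\overline C_p$ and $\kappa=1+(\min_k\lambda_k)^-$, then
\begin{equation}\label{eq:gain}
 \eta(\lambda|i)\ge\frac{c\,\kappa^2}{\kappa+\lambda_i^+},\qquad 1\le i\le n .
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume that $\lambda\in C_p$. Let $j\ne i$ be the index of a smallest entry of $\lambda|i$, and let $\nu$ denote the remaining $n-2$ entries. As a function of its $i$-th and $j$-th variables,
\[
 P(x,y,\nu)=A\bigl((x-b)(y-b)-w\bigr),\qquad A=\partial_i\partial_jP(\lambda)>0,
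\]
where $b$ and $w$ depend only on $\nu$. Since $\partial_iP(\lambda)=A(\lambda_j-b)$ and $\partial_jP(\lambda)=A(\lambda_i-b)$ are positive, we have $b<\min_k\lambda_k$.

We first bound $w$ from below. Let $z$ be the infimum of those $x$ for which $(x,x,\nu)\in C_p$. Then $z\ge b$, and $\widehat\lambda=(z,z,\nu)$ lies in $\partial C_p$. Thus $w=\gamma^2$, where $\gamma=z-b\ge0$. At $\widehat\lambda$ we have $\partial_iP=\partial_jP=A\gamma$. For $k\ne i,j$, the identity \eqref{eq:difference} and the inequality $\lambda_k>b$ give
\[
 \partial_kP=\partial_iP+(z-\lambda_k)\partial_i\partial_kP\le\gamma\,(A+\partial_i\partial_kP)
 \quad\text{at }\widehat\lambda .
\]
Summing, we find $DP(\widehat\lambda)\le n\gamma\,D^2P(\widehat\lambda)$. As $D^2P(\widehat\lambda)\ge A>0$, Lemma~\ref{lem:derivatives} yields $\gamma\ge c/n$. If $z\le0$, Lemma~\ref{lem:negative} at $\widehat\lambda$ gives $|z|\le n\gamma$. In all cases $-b=\gamma-z\le(n+1)\gamma$. Hence
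\[
 \gamma\ge c'(1+b^-).
\]
Since $P(\lambda)>0$, it follows that
\begin{equation}\label{eq:hyperbola}
 \lambda_j-b\ge\frac{\gamma^2}{\lambda_i-b}
 \ge\frac{c'^2(1+b^-)^2}{1+b^-+\lambda_i^+}
 \ge\frac{c'^2\kappa^2}{\kappa+\lambda_i^+}.
\end{equation}
The last step uses $1+b^-\ge\kappa$.

It remains to compare $\lambda_j-b$ with $\eta_0=\eta(\lambda|i)$. The function $t\mapsto\partial_iP(\lambda-t\one)$ is convex on $[0,\eta_0]$, because $D^2\partial_iP\ge0$ on $C_p'$. It vanishes at $t=\eta_0$. Therefore
\[
 A(\lambda_j-b)=\partial_iP(\lambda)\le\eta_0\sum_{k\ne i}\partial_i\partial_kP(\lambda)\le nA\eta_0 .
\]
Here $\partial_i\partial_kP\le\partial_i\partial_jP$ follows from \eqref{eq:difference} for $\partial_iP$ and from $\lambda_j\le\lambda_k$. Together with \eqref{eq:hyperbola}, this proves \eqref{eq:gain}.
\end{proof}

\subsection{Restriction to hyperplanes}

Let $Y$ be a symmetric bilinear form on $\R^n$ and $e$ a unit vector. We denote by $\eta_e(Y)$ the value of $\eta$ at the eigenvalues of $Y|_{e^\perp}$. The function $\eta_e$ is concave and nondecreasing, and $\eta_e(Y+tI)=\eta_e(Y)+t$. In particular, it is $1$-Lipschitz for the operator norm.

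\begin{lemma}\label{lem:compression}
If $Y=\operatorname{diag}(\lambda)$ and $e=(e_1,\ldots,e_n)$, then $\eta_e(Y)\ge\sum_ie_i^2\,\eta(\lambda|i)$.
\end{lemma}

\begin{proof}
Order $\lambda_1\ge\cdots\ge\lambda_n$, and let $\mu_1\ge\cdots\ge\mu_{n-1}$ be the eigenvalues of $Y|_{e^\perp}$. Set $\bar\mu=\sum_ie_i^2(\lambda|i)$. For $1\le m\le n-1$, let $Z=(Y-\lambda_{m+1}I)^+$. Since $Y\le\lambda_{m+1}I+Z$ and $Z\ge0$,
\[
 \sum_{k\le m}\mu_k\le m\lambda_{m+1}+\tr Z-Z(e,e)
 =\sum_{k\le m}\lambda_k-\sum_ie_i^2(\lambda_i-\lambda_{m+1})^+
 =\sum_{k\le m}\bar\mu_k .
\]
Equality holds for $m=n-1$. Thus $\mu$ is majorized by $\bar\mu$, and so it is a convex combination of permutations of $\bar\mu$. Symmetry and concavity give $\eta(\mu)\ge\eta(\bar\mu)\ge\sum_ie_i^2\eta(\lambda|i)$.
\end{proof}

We now turn \eqref{eq:gain} into a lower bound that is affine in $Y$, so that it can be integrated.

\begin{proposition}\label{prop:linear}
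There is $c_0>0$ such that every $Y\in\overline C_p$ and every unit vector $e$ satisfy $\eta_e(Y)>0$ and
\[
 \eta_e(Y)\ge c_0\bigl(\tau-2\tau^2Y(\xi,\xi)\bigr)
 \qquad\text{whenever }\ 0<\tau\le\tfrac14,\quad|\xi|\le1,\quad|\langle e,\xi\rangle|\ge\tfrac12 .
\]
\end{proposition}

\begin{proof}
Let $\lambda$ be the eigenvalues of $Y$, and let $\kappa$ be as in Proposition~\ref{prop:gain}. Then $\kappa+\lambda_i^+\le\lambda_i+2\kappa$, and $Z=Y+2\kappa I$ is positive definite. Lemma~\ref{lem:compression} and \eqref{eq:gain} imply
\[
 \eta_e(Y)\ge c\,\kappa^2\langle Z^{-1}e,e\rangle>0 .
\]
Apply the inequality $\langle Z^{-1}v,v\rangle\ge2\langle v,v'\rangle-\langle Zv',v'\rangle$ with $v=\kappa e$ and $v'=\pm\tau\xi$. We obtain
\[
 \kappa^2\langle Z^{-1}e,e\rangle\ge\kappa\tau-2\kappa\tau^2-\tau^2Y(\xi,\xi)\ge\tfrac12\tau-\tau^2Y(\xi,\xi). \qedhere
\]
\end{proof}

\subsection{A concave operator}

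For $\lambda\in\Gamma_d$, set
\[
 f(\lambda)=\sup\{s>0:\lambda/s\in C_p\}.
\]
By Proposition~\ref{prop:cones} and \eqref{eq:normalization}, $f$ is positive, finite, symmetric, concave and homogeneous of degree one. Moreover, $C_p=\{f>1\}$ and $\partial C_p=\{f=1\}$. Since $\lambda-f(\lambda)\one\in\overline\Gamma_d$, the function $f$ tends to zero at $\partial\Gamma_d$. Write $f_i=\partial_if$ and $\cF=\sum_if_i$.

\begin{lemma}\label{lem:operator}
The function $f$ is smooth on $\Gamma_d$, with $f_i>0$ and $\cF\ge1/r_0$. If $\lambda_i\le0$, then $f_i\ge\cF/(n^2+n)$.
\end{lemma}

\begin{proof}
Let $\lambda\in\partial C_p$. By Proposition~\ref{prop:gain}, $\lambda|i\in C_p'$, so $\partial_iP(\lambda)>0$ for every $i$. The vector $\nabla P(\lambda)$ is thus an inner normal of the convex set $C_p$. It pairs nonnegatively with $\overline\Gamma_d$ by Proposition~\ref{prop:cones}(3). Since $\lambda-\one\in\overline\Gamma_d$, we get $\lambda\cdot\nabla P\ge DP>0$. The implicit function theorem shows that $f$ is smooth and that $\nabla f=\nabla P/(\lambda\cdot\nabla P)$ on $\partial C_p$. Concavity and homogeneity give $\cF\ge f(\one)=1/r_0$.

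Suppose that $\lambda_i\le0$, and let $\lambda_k$ be a smallest entry. By \eqref{eq:difference}, $\partial_kP$ is the largest first derivative of $P$. If $k\ne i$, then Lemma~\ref{lem:negative} gives
\[
 \partial_kP=\partial_iP+(\lambda_i-\lambda_k)\partial_i\partial_kP\le(n+1)\partial_iP .
\]
This proves the last assertion on $\partial C_p$, and hence on $\Gamma_d$ by homogeneity.
\end{proof}

Let $F(U)$ be the value of $f$ at the eigenvalues of $U$. Equation \eqref{eq:main} becomes
\begin{equation}\label{eq:concave}
 F(U)=\psi,\qquad U=\chi+\nabla^2u\in\Gamma_d .
\end{equation}
We denote the linearized operator by $L=F^{ij}\nabla_i\nabla_j$. The function $F$ is concave. At a diagonal matrix $U$ with $\lambda_1\ge\cdots\ge\lambda_n$, we have $F^{ij}=f_i\delta_{ij}$ and $f_1\le\cdots\le f_n$. The usual formula for second derivatives (see \cite[Section~4]{Sze18}) gives
\begin{equation}\label{eq:second}
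 -F^{ij,rs}X_{ij}X_{rs}\ge2\sum_{\lambda_i<\lambda_1}\frac{f_i-f_1}{\lambda_1-\lambda_i}X_{1i}^2
\end{equation}
for every symmetric matrix $X$.

\section{Construction of a subsolution}\label{sec:barrier}

Let $u$ be as in Theorem~\ref{thm:interior}. Fix $0<R\le1$ such that $4R$ is smaller than both $\dist(\Omega',M\setminus\Omega)$ and the injectivity radius at every point of $\overline\Omega$. Fix $o\in\Omega'$ and write $B_r=B_r(o)$. We call a constant \emph{uniform} if it depends only on the data listed in Theorem~\ref{thm:interior}.

\subsection{The gradient estimate}

The following argument is the standard one for Hessian equations \cite{Tru97,CW01}. We include it because the linear dependence on the oscillation is needed in Section~\ref{sec:closed}.

\begin{lemma}\label{lem:gradient}
We have $\sup_{B_{2R}}|\nabla u|\le C(1+\osc_\Omega u)$, where the uniform constant $C$ does not depend on $\osc_\Omega u$.
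\end{lemma}

\begin{proof}
Fix $x_1\in B_{2R}$. Put $m=1+\osc_\Omega u$ and normalize $0\le u\le m$. On $B_R(x_1)$, consider
\[
 G=\log\zeta+\log|\nabla u|+\varphi(u),\qquad
 \zeta=1-\frac{\dist(x_1,\cdot)^2}{R^2},\qquad
 \varphi(u)=-\tfrac13\log(2m-u).
\]
Then $1/(6m)\le\varphi'\le1/(3m)$ and $\varphi''=3\varphi'^2$. We may assume that $\nabla u(x_1)\ne0$, so that $G$ has an interior maximum. At that point choose an orthonormal frame with $\nabla u=ve_1$, $v>0$. It suffices to show that $\zeta v\le Cm$ there.

Suppose that $\zeta v\ge Nm$ for a large constant $N$. The equation $\nabla G=0$ reads
\begin{equation}\label{eq:gradient-critical}
 \frac{u_{1i}}v=-\varphi'v\,\delta_{1i}-\frac{\zeta_i}\zeta .
\end{equation}
Since $1/\zeta\le v/(Nm)$ and $v^2/m\ge N^2$, for large $N$ we obtain
\[
 U_{11}\le-\frac{v^2}{24m},\qquad|U_{1i}|\le\frac{Cv^2}{Nm}\quad(i>1).
\]
After increasing $N$, we have $|(U-U_{11}I)e_1|^2\le U_{11}^2/2$. Hence the projection of $e_1$ to the positive eigenspaces of $U$ has squared length at most $1/2$. Lemma~\ref{lem:operator} then gives $F^{11}\ge c\cF$.

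Differentiating \eqref{eq:concave} and commuting derivatives, we find $F^{ij}u_{1ij}\ge-Cv\cF$. By \eqref{eq:gradient-critical},
\[
 L\log|\nabla u|\ge\frac{F^{ij}u_{1ij}}v-\frac{F^{ij}u_{1i}u_{1j}}{v^2}
 \ge-2\varphi'^2v^2F^{11}-\frac{C\cF}{\zeta^2}.
\]
Also $Lu=\psi-F^{ij}\chi_{ij}\ge-C\cF$ and $L\log\zeta\ge-C\cF/\zeta^2$. Adding these inequalities gives
\[
 0\ge LG\ge\varphi'^2v^2F^{11}-\frac{C\cF}{\zeta^2}.
\]
Thus $\zeta v\le Cm$, as required.
\end{proof}

\subsection{Regularization over many scales}

Fix a smooth radial probability density $\rho$ on $\R^n$ that is positive on the open unit ball and vanishes outside it. For $x\in\overline B_R$ and $0<s\le R$, define
\[
 u_s(x)=\int_{T_xM}u(\exp_xs\xi)\,\rho(\xi)\,\rd\xi .
\]
Let $K=1+\sup_{B_{2R}}|\nabla u|$, which is uniformly bounded by Lemma~\ref{lem:gradient}. Then $|u_s-u|\le Ks$.

\begin{lemma}\label{lem:mollifier}
We have $|\nabla u_s|\le C$ and $|\nabla^2u_s|\le C/s$. For each $x\in\overline B_R$ there are symmetric forms $Y_{s,\xi}\in\overline C_p$ on $T_xM$, depending continuously on $0<s\le R$ and $|\xi|\le1$, such that
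\begin{gather}
 \left|\psi(x)^{-1}(\chi+\nabla^2u_s)(x)-\int Y_{s,\xi}\,\rho(\xi)\,\rd\xi\right|\le Cs,\label{eq:average}\\
 \int_{s_1}^{s_0}Y_{s,\xi}(\xi,\xi)\,\rd s\le C\qquad\text{for all }0<s_1<s_0\le R.\label{eq:radial}
\end{gather}
The constant $C$ is uniform.
\end{lemma}

\begin{proof}
Write $y=\exp_xs\xi$, and let $\Pi$ be parallel transport from $x$ to $y$ along the radial geodesic. Set
\[
 Y_{s,\xi}=\psi(x)^{-1}\bigl(\Pi^*U(y)+Asg\bigr),\qquad A=r_0\sup_\Omega|\nabla\psi|.
\]
Let $V=\Pi^*U(y)/\psi(y)\in\partial C_p$ and $\theta=\psi(y)/\psi(x)$. If $\theta\ge1$, then $\theta V\in\overline C_p$. If $\theta<1$, then $\theta V+(1-\theta)r_0g\in\overline C_p$ by convexity. In both cases $Y_{s,\xi}\in\overline C_p$. Moreover,
\[
 \psi(x)\,Y_{s,\xi}(\xi,\xi)=\frac{\rd^2}{\rd s^2}u(\exp_xs\xi)+O(1).
\]
The gradient bound now gives \eqref{eq:radial}.

Since $U\in\Gamma_2$, we have $|U|\le\tr U$, and so $|\nabla^2u|\le\Delta u+C$. The image of $\rho\,\rd\xi$ under $\xi\mapsto y$ has a smooth density $k_s$ supported in $\overline{B_s(x)}$, with $|\nabla k_s|\le Cs^{-n-1}$. Integrating by parts, we obtain
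\begin{equation}\label{eq:mass}
 \int|\nabla^2u|(y)\,\rho\,\rd\xi\le C-\int_M\langle\nabla u,\nabla k_s\rangle\le\frac Cs .
\end{equation}

Let $v\in T_xM$ be a unit vector, let $x(t)=\exp_xtv$, and let $\xi(t)$ be the parallel extension of $\xi$ along $x(t)$. Put $y(t)=\exp_{x(t)}s\xi(t)$. Since $\rho$ is radial, $u_s(x(t))=\int u(y(t))\rho\,\rd\xi$. Hence
\[
 \nabla^2u_s(v,v)=\int\Bigl(\nabla^2u(\dot y,\dot y)+\langle\nabla u,\nabla_t\dot y\rangle\Bigr)\Big|_{t=0}\rho\,\rd\xi .
\]
The vector $\dot y(0)$ is the end value of the Jacobi field along the radial geodesic with $J(0)=v$ and $J'(0)=0$. Thus $|\dot y(0)-\Pi v|\le Cs^2$. The vector $\nabla_t\dot y(0)$ depends smoothly on $(x,v,s\xi)$ and vanishes when $s\xi=0$, so its length is at most $Cs$. Using \eqref{eq:mass}, we conclude that
\[
 \nabla^2u_s(x)=\int\Pi^*\nabla^2u(y)\,\rho\,\rd\xi+O(s).
\]
Since $\Pi^*\chi(y)=\chi(x)+O(s)$, this proves \eqref{eq:average}. The same formulas give the bounds for $\nabla u_s$ and $\nabla^2u_s$.
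\end{proof}

\begin{proposition}\label{prop:barrier}
There are uniform constants $\delta,N,C>0$ and a function $\underline u\in C^\infty(\overline B_R)$ such that
\[
 \underline u(o)\ge u(o)+\delta,\qquad\underline u<u\ \text{ on }\partial B_R,\qquad
 |\underline u-u|+|\nabla\underline u|\le C,
\]
and, for every unit tangent vector $e$,
\begin{equation}\label{eq:subsolution}
 \psi^{-1}\bigl(\chi+\nabla^2\underline u-\delta g+N\,e\otimes e\bigr)\in C_p\quad\text{on }\overline B_R .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Lambda\ge1$ be a constant to be chosen. Until it is fixed, no constant $C$ depends on $\Lambda$. Set
\[
 s_0=\min\Bigl\{R,\frac1{4\Lambda}\Bigr\},\qquad s_1=e^{-\Lambda^2}s_0,\qquad
 \rd\pi=\frac1Z\frac{\rd s}{s^2}\ \text{ on }[s_1,s_0],
\]
where $Z$ makes $\pi$ a probability measure. Its mean is
\[
 \bar s=\int s\,\rd\pi=\frac{\Lambda^2}Z .
\]
Define $w=\int u_s\,\rd\pi(s)$, so that $|w-u|\le K\bar s$.

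Fix $x\in\overline B_R$ and a unit vector $e\in T_xM$. The set $\Sigma=\{|\xi|\le1:|\langle e,\xi\rangle|\ge1/2\}$ has $\rho$-measure $m_0>0$, which depends only on $n$. For $\xi\in\Sigma$, we apply Proposition~\ref{prop:linear} with $\tau=\Lambda s$. By \eqref{eq:radial},
\[
 \int\eta_e(Y_{s,\xi})\,\rd\pi
 \ge c_0\left(\Lambda\bar s-\frac{2\Lambda^2}Z\int_{s_1}^{s_0}Y_{s,\xi}(\xi,\xi)\,\rd s\right)
 \ge c_0(\Lambda-C)\bar s .
\]
For $\xi\notin\Sigma$ we use only $\eta_e(Y_{s,\xi})\ge0$. Since $\eta_e$ is concave and $1$-Lipschitz, \eqref{eq:average} yields
\begin{equation}\label{eq:total-gain}
 \eta_e\bigl(\psi^{-1}(\chi+\nabla^2w)\bigr)
 \ge\iint\eta_e(Y_{s,\xi})\,\rho\,\rd\xi\,\rd\pi-C\bar s
 \ge(c_0m_0\Lambda-C)\bar s .
\end{equation}

Now put
\[
 \underline u=w+K\bar s\Bigl(2-\frac{4\dist(o,\cdot)^2}{R^2}\Bigr).
\]
Then $\underline u-u\ge K\bar s$ at $o$, and $\underline u-u\le-K\bar s$ on $\partial B_R$. The Hessian of the added term is bounded by $C\bar s$. In view of \eqref{eq:total-gain}, we can fix a uniform $\Lambda$ so large that the tensor $V=\psi^{-1}(\chi+\nabla^2\underline u)-\bar sg$ satisfies
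\[
 \eta_e(V)\ge\bar s\quad\text{for every unit vector }e .
\]
The numbers $s_1$ and $\bar s$ are now uniform, and $|V|\le C/s_1$ by Lemma~\ref{lem:mollifier}.

Consider all pairs $(V,e)$ in $\R^n$ with $|V|\le C/s_1$ and $\eta_e(V)\ge\bar s$. They form a compact set. As $t\to\infty$, one eigenvalue of $V+t\,e\otimes e$ tends to $+\infty$, and the others tend to the eigenvalues of $V|_{e^\perp}$. The latter lie in $C_p'$, so $V+t\,e\otimes e\in C_p$ for large $t$. This condition is open in $(V,e)$ and monotone in $t$. By compactness, a uniform value $t=N'$ works for all pairs. We obtain the proposition with $\delta=\bar s\min\{1,\inf\psi\}$ and $N=N'\sup\psi$.
\end{proof}

\section{Interior regularity}\label{sec:interior}

\subsection{The second-order estimate}

We adapt the argument of Chou-Wang~\cite{CW01} to the function $\underline u$, which need not be admissible.

\begin{proof}[Proof of Theorem~\ref{thm:interior}]
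In view of Lemma~\ref{lem:gradient}, it suffices to bound the largest eigenvalue of $U$ at $o$. Let
\[
 \zeta=\underline u-u,\qquad q=|\nabla u|^2,\qquad\phi(q)=-\tfrac13\log(2K^2-q).
\]
Then $\phi''=3\phi'^2$, and $\phi'$ lies between two positive uniform constants. The set $\{\zeta>0\}$ contains $o$ and is relatively compact in $B_R$. For a constant $\beta\ge20$ to be chosen, we maximize
\[
 \zeta^\beta\,U(\xi,\xi)\,e^{\phi(q)}
\]
over the unit vectors $\xi$ based in this set. Suppose that the maximum is attained at $(x_0,e_1)$. Choose an orthonormal frame at $x_0$ in which $U$ is diagonal, with $\lambda_1\ge\cdots\ge\lambda_n$, and extend it by parallel transport along radial geodesics. We may assume that $\lambda_1\ge1$. Note that $|U|\le n\lambda_1$. Write
\[
 X_i=\frac{U_{11,i}}{\lambda_1},\qquad\cS=\sum_if_i\lambda_i^2 .
\]
The constants $c$ and $C$ below are uniform and independent of $\beta$.

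At $x_0$, the first and second derivative tests give
\begin{equation}\label{eq:critical}
 \beta\frac{\zeta_i}\zeta+X_i+\phi'q_i=0
\end{equation}
and
\begin{equation}\label{eq:maximum}
 0\ge\frac{\beta L\zeta}\zeta+\frac1{\lambda_1}\sum_if_iU_{11,ii}+\phi'Lq
 +\sum_if_i\Bigl(3\phi'^2q_i^2-X_i^2-\beta\frac{\zeta_i^2}{\zeta^2}\Bigr).
\end{equation}

We estimate these terms in turn. By \eqref{eq:subsolution} with $e=e_1$, the value of $F$ at $\chi+\nabla^2\underline u-\delta g+Ne_1\otimes e_1$ is at least $\psi=F(U)$. The concavity of $F$ therefore implies
\begin{equation}\label{eq:L-zeta}
 L\zeta\ge\delta\cF-Nf_1\ge\delta\cF-\frac{N\cS}{\lambda_1^2}.
\end{equation}
Differentiating \eqref{eq:concave} once and using $\cF\ge1/r_0$, we get
\begin{equation}\label{eq:L-q}
 Lq\ge2\sum_if_iu_{ii}^2-C\cF\ge\cS-C\cF .
\end{equation}

Let $I=\{i:f_i>4f_1\text{ and }\lambda_i>-\lambda_1/4\}$. For $i\in I$, we have $\lambda_i<\lambda_1$ and
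\[
 \frac{2(f_i-f_1)}{\lambda_1-\lambda_i}\ge\frac{6f_i}{5\lambda_1}.
\]
Commuting covariant derivatives gives $U_{11,ii}=U_{ii,11}+O(\lambda_1)$ and $U_{1i,1}=U_{11,i}+O(1)$. We differentiate \eqref{eq:concave} twice and apply \eqref{eq:second} to obtain
\begin{equation}\label{eq:fourth}
 \frac1{\lambda_1}\sum_if_iU_{11,ii}\ge\frac65\sum_{i\in I}\frac{f_iU_{1i,1}^2}{\lambda_1^2}-C\cF
 \ge\frac{11}{10}\sum_{i\in I}f_iX_i^2-C\cF .
\end{equation}

For $i\in I$, equation \eqref{eq:critical} and $\beta\ge20$ give $\beta\zeta_i^2/\zeta^2\le\frac1{10}(X_i^2+\phi'^2q_i^2)$. Hence the terms with $i\in I$ in the last sum of \eqref{eq:maximum} are absorbed by the sum in \eqref{eq:fourth}.

For $i\notin I$, we have $f_i\le16\cS/\lambda_1^2$. We also have $X_i^2\le2\beta^2\zeta_i^2/\zeta^2+2\phi'^2q_i^2$ by \eqref{eq:critical}. Since $|\nabla\zeta|\le C$, these indices contribute at least $-C\beta^2\cS/(\zeta\lambda_1)^2$.

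Combining this with \eqref{eq:L-zeta}--\eqref{eq:fourth}, we arrive at
\[
 0\ge\Bigl(\frac{\beta\delta}\zeta-C\Bigr)\cF
 +\Bigl(c-\frac{C\beta^2}{\zeta^2\lambda_1^2}-\frac{\beta N}{\zeta\lambda_1^2}\Bigr)\cS .
\]
Since $\zeta\le C$, a uniform choice of $\beta$ makes the first coefficient nonnegative. It follows that $\zeta\lambda_1$ is uniformly bounded at $x_0$. The maximum of the test function is then uniformly bounded. As $\zeta(o)\ge\delta$, this bounds the largest eigenvalue of $U(o)$.
\end{proof}

By Theorem~\ref{thm:interior}, the eigenvalues of $\psi^{-1}U$ over $\Omega'$ stay in a compact subset of $\partial C_p\subset\Gamma_d$. Equation \eqref{eq:concave} is therefore concave and uniformly elliptic there. The Evans-Krylov theorem and the Schauder estimates \cite[Chapters~6 and~17]{GT01} bound all higher derivatives of $u$ on smaller sets, in terms of the corresponding norms of the data.

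\subsection{Viscosity solutions}

We use the following special case of a theorem of Guan~\cite{Gua23}. Let $f$ be smooth, symmetric and concave on $\Gamma_d$, with $f_i>0$, and suppose that $f$ tends to zero at $\partial\Gamma_d$. Let $B\subset\R^n$ be a ball. Suppose that $v\in C^\infty(\overline B)$ satisfies $\nabla^2v\in\Gamma_d$ and $F(\nabla^2v)\ge1$. Then $F(\nabla^2u)=1$ has an admissible solution $u\in C^\infty(\overline B)$ with $u=v$ on $\partial B$.

\begin{proposition}\label{prop:viscosity}
Every viscosity solution of $\nabla^2u\in\partial C_p$ is smooth.
\end{proposition}

\begin{proof}
Let $B$ be a ball that is relatively compact in the domain of $u$. We may assume that $B=\{|x|<R\}$. Choose $\varphi_j\in C^\infty(\overline B)$ converging uniformly to $u$. For large $A_j$, the function $\varphi_j+A_j(|x|^2-R^2)$ has Hessian in $C_p$. By Guan's theorem there is $u_j\in C^\infty(\overline B)$ with $\nabla^2u_j\in\partial C_p$ and $u_j=\varphi_j$ on $\partial B$.

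For $\varepsilon>0$, we have $\nabla^2u_j+2\varepsilon I\in C_p$ and $\nabla^2u_j-2\varepsilon I\notin\overline C_p$. Thus $u-u_j-\varepsilon|x|^2$ has no interior minimum, and $u-u_j+\varepsilon|x|^2$ has no interior maximum. Letting $\varepsilon\to0$ gives
\[
 \sup_B|u-u_j|\le\sup_{\partial B}|u-\varphi_j|\longrightarrow0 .
\]
In particular, the oscillations of the $u_j$ are bounded. The interior estimates then show that $u_j\to u$ smoothly on compact subsets of $B$.
\end{proof}

\section{Existence on closed manifolds}\label{sec:closed}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
Let $(t,u)$ and $(t',u')$ be two solutions. At a minimum of $u-u'$,
\[
 \chi+tg+\nabla^2u\ge\chi+t'g+\nabla^2u'+(t-t')g .
\]
Both solutions take values in $\psi\,\partial C_p$, so $t\le t'$. By symmetry $t=t'$. The strong maximum principle then shows that $u-u'$ is constant, and hence zero.

For existence, set $\chi_\theta=\theta\chi+(1-\theta)r_0\psi g$ and consider
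\begin{equation}\label{eq:path}
 F(\chi_\theta+tg+\nabla^2u)=\psi,\qquad\int_Mu=0,\qquad0\le\theta\le1 .
\end{equation}
Since $r_0\one\in\partial C_p$, the pair $(0,0)$ is a solution for $\theta=0$.

The linearization is $(\dot t,v)\mapsto\dot t\cF+Lv$. It is Fredholm of index zero from $\R\times\{v\in C^{2,\alpha}:\int_Mv=0\}$ to $C^\alpha$. If $\dot t\cF+Lv=0$, then evaluating at a maximum and a minimum of $v$ gives $\dot t=0$, and so $v=0$. The set of $\theta$ for which \eqref{eq:path} has a smooth solution is therefore open.

We prove that this set is closed by giving bounds independent of $\theta$. At a maximum of $u$ we have $\psi^{-1}(\chi_\theta+tg)\in\overline C_p$. At a minimum of $u$ this tensor is not in $C_p$. Hence $|t|\le C$. It follows from \eqref{eq:normalization} that $\Delta u\ge-C$, and Green's formula gives
\[
 \int_M\bigl(\sup_Mu-u\bigr)\le C .
\]
By Lemma~\ref{lem:gradient}, $|\nabla u|\le C_1(1+\osc_Mu)$ on $M$. On the ball of radius $1/(2C_1)$ about a minimum point of $u$, we thus have
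\[
 \sup_Mu-u\ge\tfrac12(\osc_Mu-1).
\]
The volume of this ball is bounded below, so $\osc_Mu\le C$. Theorem~\ref{thm:interior} and the higher-order estimates now bound $u$ in every $C^k$ norm. Thus \eqref{eq:path} is solvable at $\theta=1$.
\end{proof}

\section{Singular solutions}\label{sec:singular}

In this section $p$ is right-Noetherian but not strongly strict. After a translation, we may assume that
\[
 r_j=r_{j+1}=0\qquad\text{for some }0\le j\le d-2 .
\]
For $i\ge j$ we have $r_i\le0$, and so $a_i=p^{(i)}(0)/i!\ge0$. Moreover, $a_j=a_{j+1}=0$. Let $m$ be the smallest index greater than $j$ with $a_m>0$. Then $j+2\le m\le d$ and $a_{m-1}=0$. We write
\[
 x=(x',x'')\in\R^{m-1}\times\R^{n-m+1},\qquad s=|x'|,\qquad\alpha=\tfrac54 .
\]

\begin{lemma}\label{lem:pogorelov}
The following statements hold.
\begin{enumerate}
\item A symmetric form that is nonpositive on a subspace of dimension $n-m+1$ does not lie in $C_p$.
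\item For each $c>0$, we have $\operatorname{diag}\bigl(cs^{\alpha-2}I_{m-1},\,cs^\alpha I_{n-m+1}\bigr)\in C_p$ for all small $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the ordered eigenvalues satisfy $\lambda_m\le0$. If $\lambda\in C_p$, then $(\lambda_1,\ldots,\lambda_{m-1},0,\ldots,0)$ also lies in $C_p$. At that point $\partial_1\cdots\partial_{m-1}P$ is a multiple of $a_{m-1}=0$. This contradicts Proposition~\ref{prop:cones}(2).

For (2), put $\Lambda=cs^{\alpha-2}$ and $\varepsilon=cs^\alpha$. As $s\to0$, we have $\Lambda\to\infty$, $\varepsilon\to0$ and $\Lambda^2\varepsilon=c^3s^{-1/4}\to\infty$. Let $I$ be a set of $h\le d$ indices. If $h\ge j$, then $\partial_IP$ has nonnegative coefficients and is positive on the positive orthant.

If $h<j$, at least $m-1-h$ of the entries outside $I$ equal $\Lambda$. There are at least $m-h$ entries outside $I$, and each is at least $\varepsilon$. Keeping the term of degree $m$ and estimating the terms of degree less than $j$, we find
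\[
 \partial_IP\ge c'\Lambda^{m-1-h}\varepsilon-C\Lambda^{j-1-h}
 \ge\Lambda^{j-1-h}\bigl(c'\Lambda^2\varepsilon-C\bigr)>0
\]
for small $s$. Proposition~\ref{prop:cones}(2) completes the proof.
\end{proof}

\subsection{A local example}

The barriers below are modeled on those of Pogorelov and Urbas \cite{Pog78,Urb90}. We use the theorem of Harvey-Lawson \cite[Section~6]{HL09}. It applies to any nonempty proper closed set of symmetric matrices that is preserved by adding nonnegative matrices. For such a set, the comparison principle holds, and the Dirichlet problem on a ball has a continuous viscosity solution for all continuous boundary data.

\begin{proposition}\label{prop:local-example}
There is a viscosity solution of $\nabla^2u\in\partial C_p$ near $0\in\R^n$ with $s^\alpha\le u\le2s^\alpha$. In particular, $u$ is not $C^{1,1}$ near $0$.
\end{proposition}

\begin{proof}
Let $v=s^\alpha(1+|x''|^2)$. For $s>0$, we have
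\[
 \nabla^2_{x'}v\ge\alpha(\alpha-1)s^{\alpha-2}I,\qquad
 \nabla^2_{x''}v=2s^\alpha I,\qquad
 |\nabla_{x'}\nabla_{x''}v|\le2\alpha s^{\alpha-1}|x''|.
\]
On a small ball $B$ about $0$, it follows that $\nabla^2v\ge\operatorname{diag}(cs^{\alpha-2}I,cs^\alpha I)$ for some $c>0$. After shrinking $B$, Lemma~\ref{lem:pogorelov}(2) gives $\nabla^2v\in C_p$ where $s>0$. No $C^2$ function touches $v$ from above where $s=0$. Hence $v$ is a viscosity subsolution on $B$.

A $C^2$ function touching $2s^\alpha$ from below has nonpositive Hessian in the $x''$ directions. By Lemma~\ref{lem:pogorelov}(1), $2s^\alpha$ is a viscosity supersolution. Also $v\le2s^\alpha$ on $\overline B$. The solution on $B$ with boundary values $v$ therefore satisfies $v\le u\le2s^\alpha$.
\end{proof}

\subsection{A closed example}

\begin{proposition}\label{prop:closed-example}
There are a metric $g$ and a smooth symmetric $2$-tensor $\chi$ on the torus $T^n$ such that $\chi+tg+\nabla^2u\in\partial C_p$ has no solution $(t,u)\in\R\times C^2(T^n)$.
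\end{proposition}

\begin{proof}
On $T^n=T^{m-1}\times T^{n-m+1}$, take
\[
 g=|\rd x'|^2+e^{2\varphi(x')}|\rd x''|^2,
\]
where $\varphi$ is smooth and equals $s^2/2$ near $x'=0$. The submanifold $S=\{x'=0\}$ is totally geodesic. Let $v=v(x')$ be smooth outside $S$ and equal to $s^\alpha$ near $S$. Its Hessian is block diagonal. Near $S$, the first block is at least $\alpha(\alpha-1)s^{\alpha-2}I$, and the second is $\langle\nabla\varphi,\nabla v\rangle I=\alpha s^\alpha I$. By Lemma~\ref{lem:pogorelov}(2), $\nabla^2v\in C_p$ on a punctured neighborhood of $S$.

Choose a smooth function $A\ge0$ that vanishes on $S$ and is large outside this neighborhood. With $\chi=Ag$, we then have
\[
 \chi+\nabla^2v\in C_p\quad\text{on }T^n\setminus S .
\]

Suppose that $(t,u)$ is a solution. Since $\alpha<2$, the minimum of $u-v$ is not attained on $S$. At a minimum point we have $\chi+\nabla^2u\ge\chi+\nabla^2v$, so $\chi+\nabla^2u\in C_p$ there. This forces $t<0$. Consequently,
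\[
 \chi+\nabla^2u\in\partial C_p+|t|g\subset C_p\quad\text{on all of }T^n .
\]
At a maximum point of $u|_S$, however, this tensor is nonpositive on $TS$, because $\chi=0$ on $S$ and $S$ is totally geodesic. This contradicts Lemma~\ref{lem:pogorelov}(1).
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
If $p$ is strongly strict, then (2) is Proposition~\ref{prop:viscosity}, and (3) follows from Theorem~\ref{thm:closed}. Otherwise, Propositions~\ref{prop:local-example} and~\ref{prop:closed-example} show that both (2) and (3) fail.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
In (1), all coefficients of $p$ below the leading one are nonpositive. If $p^{(j)}$ is a monomial, then $r_j=0$. Otherwise it has exactly one positive root, at which $p^{(j+1)}>0$, and it follows that $r_j>r_{j+1}$. Thus $p$ is right-Noetherian. It is strongly strict exactly when $p^{(k-2)}$ is not a monomial.

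In (2), we have $r_0>0$, $r_j=0$ for $1\le j\le k-2$, and $r_{k-1}<0$. These numbers are strictly decreasing exactly when $k\le3$.

In (3), Rolle's theorem shows that $p$ is right-Noetherian. If $r_j$ is a simple root of $p^{(j)}$, then $r_{j+1}<r_j$, and $r_{j+1}$ is a simple root of $p^{(j+1)}$. If $r_0$ is a multiple root of $p$, then $r_1=r_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Che21} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian-Yang-Mills equation}, Invent. Math. \textbf{225} (2021), 529--602.

\bibitem{CNX26} G. Chen, S. Nie and Y. Xu, \emph{A numerical criterion for complex Hessian type equations on projective manifolds}, arXiv:2608.03815.

\bibitem{CW01} K.-S. Chou and X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

\bibitem{Del03} Ph. Delano\"e, \emph{Hessian equations on compact non-negatively curved Riemannian manifolds}, Calc. Var. Partial Differential Equations \textbf{16} (2003), 165--176.

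\bibitem{FM26a} H. Fang and B. Ma, \emph{Ideal G{\aa}rding polynomials}, preprint, 2026.

\bibitem{FM26b} H. Fang and B. Ma, \emph{Spectral G{\aa}rding elliptic equations}, arXiv:2610.15434.

\bibitem{FLZZ26a} J. Fu, X. Li, D. Zhang and Z. Zhang, \emph{Nakai-Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds}, arXiv:2609.40238.

\bibitem{FLZZ26b} J. Fu, X. Li, D. Zhang and Z. Zhang, \emph{On semistable Hessian type equations}, arXiv:2611.41861.

\bibitem{GT01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem{Gua14} B. Guan, \emph{Second-order estimates and regularity for fully nonlinear elliptic equations on Riemannian manifolds}, Duke Math. J. \textbf{163} (2014), 1491--1524.

\bibitem{Gua23} B. Guan, \emph{The Dirichlet problem for fully nonlinear elliptic equations on Riemannian manifolds}, Adv. Math. \textbf{415} (2023), 108899.

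\bibitem{GS25} P. Guan and M. Sroka, \emph{A special concavity property for positive Hessian quotient operators}, arXiv:2509.16406.

\bibitem{HL09} F. R. Harvey and H. B. Lawson, Jr., \emph{Dirichlet duality and the nonlinear Dirichlet problem}, Comm. Pure Appl. Math. \textbf{62} (2009), 396--443.

\bibitem{Hei59} E. Heinz, \emph{On elliptic Monge-Amp\`ere equations and Weyl's embedding problem}, J. Analyse Math. \textbf{7} (1959), 1--52.

\bibitem{Inh26} \emph{Interior estimates for inhomogeneous Hessian quotient equations}, arXiv:2612.24198.

\bibitem{Kry95} N. V. Krylov, \emph{On the general notion of fully nonlinear second-order elliptic equations}, Trans. Amer. Math. Soc. \textbf{347} (1995), 857--895.

\bibitem{LW26a} Z. Li and K. Wu, \emph{Interior Hessian estimates for the quadratic Hessian equation}, arXiv:2608.23233.

\bibitem{LW26b} Z. Li and K. Wu, \emph{Interior Hessian estimates for $k$-convex solutions of Hessian quotient equations}, arXiv:2610.18252.

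\bibitem{Lin23} C.-M. Lin, \emph{On the convexity of general inverse $\sigma_k$ equations}, J. Funct. Anal. \textbf{285} (2023), 110038.

\bibitem{Lu25} S. Lu, \emph{Interior $C^2$ estimate for Hessian quotient equation in general dimension}, Ann. PDE \textbf{11} (2025), article 17.

\bibitem{Moo21} C. Mooney, \emph{Strict $2$-convexity of convex solutions to the quadratic Hessian equation}, Proc. Amer. Math. Soc. \textbf{149} (2021), 2473--2477.

\bibitem{Pog78} A. V. Pogorelov, \emph{The Minkowski multidimensional problem}, Winston, Washington, DC, 1978.

\bibitem{QY26} G. Qiu and J. Yan, \emph{Interior estimates for Hessian quotient equations}, arXiv:2609.24549.

\bibitem{SY25} R. Shankar and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension four}, Ann. of Math. (2) \textbf{201} (2025), 489--513.

\bibitem{Sro25} M. Sroka, \emph{Remarks on Hessian quotient equations on Riemannian manifolds}, J. Funct. Anal. \textbf{289} (2025), 111123.

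\bibitem{Sze18} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. \textbf{109} (2018), 337--378.

\bibitem{Tru97} N. S. Trudinger, \emph{Weak solutions of Hessian equations}, Comm. Partial Differential Equations \textbf{22} (1997), 1251--1261.

\bibitem{Urb90} J. Urbas, \emph{On the existence of nonclassical solutions for two classes of fully nonlinear elliptic equations}, Indiana Univ. Math. J. \textbf{39} (1990), 355--382.

\bibitem{Urb02} J. Urbas, \emph{Hessian equations on compact Riemannian manifolds}, in: Nonlinear problems in mathematical physics and related topics II, Kluwer/Plenum, New York, 2002, 367--377.

\bibitem{WY14} D. Wang and Y. Yuan, \emph{Hessian estimates for special Lagrangian equations with critical and supercritical phases in general dimensions}, Amer. J. Math. \textbf{136} (2014), 481--499.

\bibitem{WY09} M. Warren and Y. Yuan, \emph{Hessian estimates for the sigma-2 equation in dimension 3}, Comm. Pure Appl. Math. \textbf{62} (2009), 305--321.

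\end{thebibliography}
\end{document}
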